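\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\P{\mathbb P}\def\E{\mathbb E}
\def\cL{\mathcal L}\def\cJ{\mathcal J}\def\cE{\mathcal E}\def\1{\mathbf 1}\def\e{\mathbf e}
\def\eps{\varepsilon}\def\TV{\mathrm{TV}}\def\Var{\operatorname{Var}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title[Minimax estimation from one orbit]{Minimax estimation of the invariant density\\ of an expanding map from one orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We observe $n$ steps of a stationary orbit of an unknown expanding map and wish to estimate its invariant density. The usual estimators treat the orbit as a weakly dependent sample and reach at best the rates of the independent case. We determine the minimax rates, which are faster by a power of $n$. For $C^{s+1}$ maps of the $d$-torus, the rate in every $L^p$ is $n^{-s/d}$ up to logarithms, instead of $n^{-s/(2s+d)}$. For $d\ge2$ we also find the rate in every dual H\"older norm. In particular, the rate $n^{-1/2}$ of Birkhoff averages can be improved by a power of $n$ if and only if $2s(s+1)>d$, and the optimal rate is then $n^{-s/d-s/(2s+2)}$. One estimator attains all these rates without knowing the smoothness or the mixing constants. On the interval, the exact $L^1$ rate is $(\log n)/n$ for piecewise expanding maps and $n^{-(1-\gamma)}$ for intermittent maps of index $0<\gamma<1$. Both are attained without tuning.
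\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an unknown expanding map with invariant density $f$. Let $X_0$ have density $f$ and let $X_i=T^i(X_0)$. We ask how well $f$, and the averages $\int\varphi f$, can be estimated from $(X_0,\dots,X_n)$.

The statistical literature regards $(X_i)$ as a weakly dependent time series. Kernel estimators are studied by Bosq and Gu\'egan (1995) \cite{BG}, Prieur (2001) \cite{Pr}, Maume-Deschamps (2006) \cite{MD} and Hang {\it et al.} (2018) \cite{HSFS}. Gannaz and Wintenberger (2010) \cite{GW} obtained adaptive results: the thresholded wavelet estimators of Donoho {\it et al.} (1996) \cite{DJKP} keep, for expanding maps, the rates of the independent and identically distributed (iid) case. Their thresholds depend on the unknown mixing constants, and they show that these rates can fail for the intermittent maps of Liverani, Saussol and Vaienti (1999) \cite{LSV}. Dedecker and Merlev\`ede (2017) \cite{DM} give $L^1$ rates for histograms, both for uniformly expanding and for intermittent maps.

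The benchmark in this literature is the iid minimax rate. It is the right one for classes of processes that contain iid sequences. But an iid sequence is never an orbit, so it gives no lower bound for dynamical systems. To our knowledge, the minimax rates for orbits were unknown. We find the following ones, up to logarithms in the first two rows and up to constants in the others.

\begin{center}\small
\begin{tabular}{@{}llll@{}}
\toprule
Maps & Loss & Classical estimators & Minimax rate\\
\midrule
$C^{s+1}$ on $\T^d$, $d\ge1$ & $L^p$ & $n^{-s/(2s+d)}$ & $n^{-s/d}$\\
$C^{s+1}$ on $\T^d$, $d\ge2$ & smooth averages & $n^{-1/2}$ & $n^{-1/2}\wedge n^{-s/d-s/(2s+2)}$\\
piecewise $C^2$ & $L^1$ & $n^{-1/3}$ \cite{DM} & $(\log n)/n$\\
intermittent, $\gamma<1/2$ & $L^1$ & $n^{-(1-\gamma)/(3-2\gamma)}$ \cite{DM} & $n^{-(1-\gamma)}$\\
intermittent, $\gamma>1/2$ & $L^1$ & $n^{-(1-\gamma)^2/(3\gamma-2\gamma^2)}$ \cite{DM} & $n^{-(1-\gamma)}$\\
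\bottomrule
\end{tabular}
\end{center}

The gain comes from the fact that each pair $(X_i,X_{i+1})$ lies on the graph of $T$. Computing $f$ from an approximation of the dynamics is an old idea in numerical analysis, see Ulam (1960) \cite{Ul}, Keller (1982) \cite{Ke}, Haydn (2004) \cite{Ha} and, for intermittent maps, Bahsoun, Bose and Duan (2015) \cite{BBD}. These works take the map as given. Wormell \cite{Wo} analyses a data-driven scheme for analytic circle maps in the limit of infinite data, and Denker and Facca (2011) \cite{DF} use estimated conjugacies to improve density estimation for some interval maps.

For smooth maps, plugging in an interpolant of $T$ gives the $L^p$ rate. Averages need more. A Fourier mode of $T$ of frequency $\Lambda$ can affect an average with a weight of order $\Lambda$, so frequencies far beyond the resolution of the data matter. We estimate their effect from one-step prediction errors. The correction resembles the Monte Carlo quadrature of Bakhvalov (1959) \cite{Bk}, and our exponent is his exponent $(s+1)/d+1/2$ multiplied by $s/(s+1)$. The main work is to show that this is optimal. For this we build maps that are uniformly very close but have different statistics, and we hide their difference by a random change of coordinates.

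Throughout, the orbit is observed without noise. One case is left open: for smooth maps of the circle our lower bounds cover all $L^p$ losses, but not the weakest norms.

Section \ref{prel} defines the estimator and the class of smooth maps. Section \ref{main} states the main result. Section \ref{ex} treats piecewise expanding and intermittent maps. All proofs are in Section \ref{proofs}.

\section{Preliminaries}\label{prel}

\subsection{Notation}
We write $\T^d=\R^d/\Z^d$, $\ell=\log n$ and $q=\lceil\ell^2\rceil$. The Lebesgue measure of a set $A$ is $|A|$. Positive constants $c,C$ may change from line to line, and depend only on the parameters of the class, of the loss and of the estimator. The sample size $n$ is large enough in terms of the same parameters. We write $a\asymp b$ when $c\le a/b\le C$.

For $s>0$, the norm $\|u\|_{C^s}$ is the sum of the suprema of the derivatives of order at most $\lceil s\rceil-1$ and of the H\"older seminorm of exponent $s+1-\lceil s\rceil$ of the last ones. Thus $\|\cdot\|_{C^1}$ is the Lipschitz norm. We put $\|\cdot\|_{C^0}=\|\cdot\|_\infty$. Besides $L^p$ losses we use the dual norms
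$$\|u\|_{-t}=\sup\Big\{\int u\varphi:\ \|\varphi\|_{C^t}\le1\Big\},\qquad t\ge0.$$
Up to constants, $t=0$ gives the total variation distance and $t=1$ the Wasserstein distance $W_1$.

The transfer operator is defined by $\int(\cL_Tu)v=\int u\,(v\circ T)$. The invariant density is $f=f_T$ and the invariant measure is $\mu$. The $\sigma$-fields $\sigma(X_k)$ decrease with $k$, and
$$\E[u(X_0)\mid X_k]=P^ku(X_k),\qquad\text{where } Pu=\cL_T(fu)/f.$$

\subsection{Density estimator}\label{est}
Fix an integer $N\ge1$, the largest regularity to which we adapt. If one of the following steps is ill-defined, we put $\widehat f_n=1$.

\emph{Interpolation.} Let $1/h=\lfloor n^{1/d}\ell^{-3}\rfloor$. For each node $z\in h\Z^d/\Z^d$, let $X_{i(z)}$ be the point nearest to $z$ among the $X_i$ with $n/2\le i<n$. Let $p_z$ be the polynomial map, of degree at most $N$ in each variable, that sends $X_{i(z')}$ to $X_{i(z')+1}$ for all $z'\in z+h\{0,\dots,N\}^d$. Take a smooth compactly supported $\chi$ whose integer translates sum to one, and set
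$$S(x)=\sum_z\chi\Big(\frac{x-z}h\Big)p_z(x),\qquad g=\cL_S^q1.$$
These computations are local, nearby points of $\T^d$ being lifted to nearby points of $\R^d$.

\emph{Correction.} Let $e_k(x)=\exp(2\pi\mathrm i\,k\cdot x)$ and $\beta_k(u)=\int ue_k$. Let $V_\Lambda$ be the Fourier multiplier $v(k/\Lambda)$, where $v$ is smooth, even, compactly supported and equal to $1$ near $0$. For $\Lambda\ge1$ one has the classical bounds
\begin{equation}\label{V}
\|V_\Lambda u\|_{C^1}\le C\Lambda\|u\|_\infty,\qquad\|u-V_\Lambda u\|_\infty\le C\Lambda^{-s}\|u\|_{C^s}.
\end{equation}
With $I=\{0,q,\dots,(\lfloor n/(2q)\rfloor-1)q\}$ and $U_{k,\Lambda}=V_\Lambda\big(\sum_{m=0}^{q-1}e_k\circ S^m\big)$, define
$$\bar\beta_k=\frac1{\#I}\sum_{i\in I}e_k(X_i),\qquad
\widehat\beta_k(\Lambda)=\beta_k(g)+\frac1{\#I}\sum_{i\in I}\big[U_{k,\Lambda}(X_{i+1})-U_{k,\Lambda}(S(X_i))\big].$$

\emph{Adaptation.} Let $2^J\le n^{1/d}<2^{J+1}$. For $0\le j\le J$ and $s'\in q^{-1}\Z\cap[0,N]$, put
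$$\rho_j=(2^{jd}/n)^{1/2},\qquad\Lambda_{j,s'}=n^{1/d}\rho_j^{-1/(s'+1)},\qquad|\beta|_j^2=\sum_{|k|_\infty\le2^j}|\beta_k|^2.$$
Let $A_n=\ell^{3N+8}$. Let $\mathcal C(s')$ be the closed convex set of probability densities $u\le n$ such that $\|u-g\|_\infty\le A_nn^{-s'/d}$ and, for all $j\le J$,
$$|\beta(u)-\bar\beta|_j\le A_n\rho_j,\qquad|\beta(u)-\widehat\beta(\Lambda_{j,s'})|_j\le A_n\Lambda_{j,s'}^{-s'}.$$
Let $\widehat s$ be the largest grid point for which $\bigcap_{s'\le\widehat s}\mathcal C(s')$ is not empty. The estimator $\widehat f_n$ is the element of least $L^2$ norm in this intersection. This is the form of Lepski's method due to Goldenshluger and Nemirovski \cite{GN}.

\subsection{Expansion assumption}
For $s>0$ and $\lambda>1$, let $\cE=\cE(s,\lambda,M)$ be the set of maps $T:\T^d\to\T^d$ with
$$|DT(x)v|\ge\lambda|v|\quad\text{for all }x,v,\qquad\|DT\|_{C^s}\le M,$$
where matrices carry the operator norm. We use the following classical facts, see \cite[Chapter 2]{Ba}.

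\begin{lem}\label{std}
There are $C$ and $\theta<1$, depending only on $d,s,\lambda,M$, such that for $T\in\cE$:
\begin{itemize}
\item[(a)] $T$ has a unique invariant density $f$, with $f\ge1/C$ and $\|f\|_{C^s}\le C$;
\item[(b)] $\|\cL_Tu\|_{C^s}\le C\|u\|_{C^s}$, $\|\cL_T^ku\|_\infty\le C\|u\|_\infty$ and $\|\cL_T^ku-f\int u\|_\infty\le C\theta^k\|u\|_{C^{s\wedge1}}$;
\item[(c)] the inverse $\tau:\R^d\to\R^d$ of a lift of $T^k$ satisfies $\|\det D\tau\|_{C^s(Q)}\le C|\tau(Q)|$ for every unit cube $Q$.
\end{itemize}
\end{lem}

Let us recall why the constants are uniform. The chain rule gives $\|D\tau\|_{C^s}\le C\lambda^{-k}$, hence (c), and summing (c) over the branches bounds $\|\cL_T^k1\|_{C^s}$. The exponential decay and the lower bound on $f$ follow from the coupling argument of \cite[Section 3]{KKM}, which uses only the expansion and distortion constants.

\section{Main results}\label{main}

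\subsection{A useful lemma}
In all our models the orbit leaves gaps of the same size as an iid sample does. This rests on the following hitting estimate.

\begin{lem}\label{hit}
Let $0<v\le1$ and let $A$ be a set such that $c_0v-C_0\theta^k\le P^k\1_A\le C_0(v+\theta^k)$ for all $k\ge1$, where $\theta<1$. Then
$$\P(X_i\notin A\text{ for all }i<n)\le Ce^{-cnv},$$
where $c,C$ depend only on $c_0,C_0,\theta$.
\end{lem}

\subsection{Near-minimax results for smooth expanding maps}
Let $\kappa=s/(2s+2)$ and
\begin{equation}\label{alpha}
\alpha=\min_{0\le\xi\le1}\alpha(\xi),\qquad\alpha(\xi)=\frac{t\xi}d+\max\Big\{\frac{1-\xi}2,\ \frac sd+\kappa(1-\xi)\Big\}.
\end{equation}
Put $\nu=2s(s+1)/d$. The two terms in the maximum are equal at $\xi=1-\nu$, so that
$$\alpha=\begin{cases}(s+t)/d&\text{if }t\le\kappa d,\\
s/d+\kappa&\text{if }t\ge\kappa d\text{ and }\nu\ge1,\\
\nu/2+(1-\nu)t/d&\text{if }\kappa d\le t\le d/2\text{ and }\nu\le1,\\
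1/2&\text{if }t\ge d/2\text{ and }\nu\le1.\end{cases}$$

\begin{theo}\label{th}
Let $d\ge1$, $0<s\le N$, $t\ge0$ and $1<\lambda<2<M$.
\begin{itemize}
\item[(i)] The estimator $\widehat f_n$, which does not depend on $s,t,\lambda,M$, satisfies
$$\sup_{T\in\cE}\E\|\widehat f_n-f_T\|_\infty\le\ell^Cn^{-s/d},\qquad\sup_{T\in\cE}\E\|\widehat f_n-f_T\|_{-t}\le\ell^Cn^{-\alpha}.$$
\item[(ii)] If $d\ge2$, or if $d=1$ and $t\le\kappa$, every estimator $\widetilde f_n$ satisfies
$$\sup_{T\in\cE}\E\|\widetilde f_n-f_T\|_{-t}\ge\ell^{-C}n^{-\alpha}.$$
\item[(iii)] If $d\ge2$ and $\varphi(x)=\cos2\pi x_1$, every real estimator $\widetilde m_n$ satisfies
$$\sup_{T\in\cE}\E\Big|\widetilde m_n-\int\varphi f_T\Big|\ge\ell^{-C}n^{-\max\{1/2,\,s/d+\kappa\}}.$$
\end{itemize}
\end{theo}

The proof is given in Sections \ref{up}--\ref{low}. The condition $\lambda<2<M$ places the doubling map in the interior of $\cE$, and is used only for the lower bounds.

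Taking $t=0$ shows that the minimax rate in $L^p$ is $n^{-s/d}$ up to logarithms, for all $d\ge1$ and $1\le p\le\infty$. For iid data with a $C^s$ density, the exponent in $\|\cdot\|_{-t}$ is $\min\{1/2,(s+t)/(2s+d)\}$, see \cite{Li}. For $t<d/2$ it is strictly smaller than $\alpha$.

Parts (i) and (iii) settle the case of smooth averages for $d\ge2$. The Birkhoff average has the optimal exponent exactly when $2s(s+1)\le d$. For maps with a Lipschitz derivative, it is beaten in dimensions $1,2,3$, and it is optimal up to logarithms from dimension $4$ on.

\section{Examples on the interval}\label{ex}

We now turn to piecewise expanding and intermittent maps, the two families considered in \cite{GW,DM}. The points $X_0,\dots,X_{n-1}$ cut $[0,1]$ into intervals, which we call \emph{gaps}. The minimizers below exist by compactness and are chosen measurably.

\subsection{Piecewise expanding maps}
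Let $\|u\|_{BV}$ be the sum of the supremum of $|u|$ and of the total variation of $u$. Let $\mathcal P(M,\theta)$ be the set of maps $T$ of $[0,1]$ such that:
\begin{itemize}
\item outside at most $M$ break points, $T$ is twice continuously differentiable with $|T'|\ge1$ and $|T''|\le M$;
\item $T$ has an invariant density $f\ge1/M$ with $\|f\|_{BV}\le M$, and $\|\cL_T^ku-f\int u\|_\infty\le M\theta^k\|u\|_{BV}$ for all $k$ and $u$.
\end{itemize}
The break points are unknown. Every mixing Lasota--Yorke map with a density bounded below lies in such a class \cite{HK}.

Let $S$ interpolate the points $(X_i,X_{i+1})$ linearly on each gap. On the two end gaps, and on any gap where the chord is horizontal, let $S$ be the identity. Let $\widehat f_n^{\,\mathcal P}$ minimize
$$\|\cL_Su-u\|_1+n^{-1}\|u\|_{BV}$$
over probability densities $u$.

\begin{theo}\label{thP}
Let $1/2\le\theta<1$ and let $M$ be large enough. Then
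$$c\,\frac{\log n}n\le\inf_{\widetilde f_n}\sup_{T\in\mathcal P(M,\theta)}\E\|\widetilde f_n-f_T\|_1\le\sup_{T\in\mathcal P(M,\theta)}\E\|\widehat f_n^{\,\mathcal P}-f_T\|_1\le C\,\frac{\log n}n.$$
\end{theo}

The logarithm reflects the modulus of continuity $\delta\log(1/\delta)$ of the invariant density, found by Keller \cite{Ke}. It is known not to be Lipschitz in general, see \cite{Ba2}.

\subsection{Intermittent maps}
Let $0<\gamma<1$ and $Y=[1/2,1]$. In the spirit of Young \cite{Yo}, let $\mathcal I(\gamma,\lambda,M)$ be the set of maps with two increasing branches, from $[0,1/2)$ onto $[0,1)$ and from $Y$ onto $[0,1]$, twice continuously differentiable away from $0$, with $T'(0)=1$ and
$$M^{-1}x^{\gamma-1}\le T''(x)\le Mx^{\gamma-1}\ \text{ on }(0,1/2),\qquad T'\ge\lambda,\ |T''|\le M\ \text{ on }Y.$$
For $\lambda\le2$ and large $M$, this class contains the Liverani--Saussol--Vaienti map, whose branches are $x+2^\gamma x^{1+\gamma}$ and $2x-1$.

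Add $1/2$ to the points that define the gaps, and let $\Delta$ be the length of the largest gap. Interpolate each branch linearly, using the data and the known values at its endpoints. Let $\widehat a$ and $\widehat b$ be the inverses of the left and right interpolants. For a function $u$ on $Y$, put
$$\widehat\cJ u=\sum_{k\ge0}\widehat\tau_k'\cdot(u\circ\widehat\tau_k)\ \text{ on }(0,1],\qquad\widehat\tau_k=\widehat b\circ\widehat a^k.$$
Let $\widehat u$ minimize $\|\widehat\cJ u-u\|_{L^\infty(Y)}+\Delta\|u\|_{C^1(Y)}$ over probability densities on $Y$, and let $\widehat f_n^{\,\mathcal I}=\widehat\cJ\widehat u/\int_0^1\widehat\cJ\widehat u$. This estimator does not use $\gamma$.

\begin{theo}\label{thI}
Let $0<\gamma<1$, $1<\lambda\le2$, and let $M$ be large enough. With $\mathcal I=\mathcal I(\gamma,\lambda,M)$,
$$c\,n^{-(1-\gamma)}\le\inf_{\widetilde f_n}\sup_{T\in\mathcal I}\E\|\widetilde f_n-f_T\|_1\le\sup_{T\in\mathcal I}\E\|\widehat f_n^{\,\mathcal I}-f_T\|_1\le C\,n^{-(1-\gamma)}.$$
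\end{theo}

There is no transition at $\gamma=1/2$, where the correlations cease to be summable. The rate is the invariant mass of $[0,1/n]$, the part of the space that the orbit may never visit.

\section{Proofs}\label{proofs}

\subsection{Proof of Lemma \ref{hit}}
Let $m=\lceil C_1/v\rceil$ and $Z=\sum_{i<m}\1_A(X_i)$. The lower bound on $P^k\1_A$ gives $\E[Z\mid X_m]\ge1$ if $C_1$ is large. Conditioning each product $\1_A(X_i)\1_A(X_j)$, $i<j$, on $X_j$, we get
$$\E[Z^2\mid X_m]\le\Big(1+2\sum_{k=1}^m\|P^k\1_A\|_\infty\Big)\E[Z\mid X_m]\le C\,\E[Z\mid X_m].$$
By the Cauchy--Schwarz inequality, $\P(Z>0\mid X_m)\ge1/C$. Since $X_m$ determines the whole future, we can apply this to $\lfloor n/m\rfloor$ consecutive blocks in turn.\qed

\subsection{Proof of Theorem \ref{th}, upper bounds}\label{up}
By Lemma \ref{std}, for every $u$ and every cube $Q$,
\begin{equation}\label{mix}
\|P^ku-\mu(u)\|_\infty\le C\theta^k\|u\|_{C^1},\qquad\|P^k\1_Q-\mu(Q)\|_\infty\le C\theta^{k/2}.
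\end{equation}
The second bound follows from the first by approximating $\1_Q$ from above and below with $\theta^{-k/2}$-Lipschitz functions. Note that $\theta^q$ is smaller than any power of $1/n$.

\subsubsection{The interpolant}
Let $\Omega$ be the event that $|X_{i(z)}-z|\le Ch/\ell$ for all nodes $z$. By Lemma \ref{hit}, $\P(\Omega^c)\le Cne^{-c\ell^2}$. On $\Omega$, the interpolation points, translated by $-z$ and divided by $h$, are within $o(1)$ of $\{0,\dots,N\}^d$. The rescaled interpolation operators are thus well defined and uniformly bounded.

Let $\pi_z$ be the Taylor polynomial of $T$ at $z$, of degree $\lceil s\rceil\le N$. It is reproduced by interpolation. So for $|z'-z|\le Ch$ the polynomial $p_{z'}-\pi_z$ is $O(h^{s+1})$ within distance $Ch$ of $z$. There we get $|\partial^a(S-\pi_z)|\le Ch^{s+1-|a|}$ for $|a|\le\lceil s\rceil+1$. It follows that
\begin{equation}\label{pilot}
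\|\partial^a(S-T)\|_\infty\le Ch^{s+1-|a|}\quad(|a|\le\lceil s\rceil),\qquad\|DS\|_{C^s}\le C.
\end{equation}
For the H\"older seminorm, use the derivatives of order $\lceil s\rceil+1$ at distances below $h$, and compare with $T$ at larger distances. In particular Lemma \ref{std} applies to $S$, with uniform constants.

Let $w=f-\cL_Sf=(\cL_T-\cL_S)f$. Then $\|w\|_{C^s}\le C$. By \eqref{pilot}, the preimages of a point under $S$ and $T$ can be paired at distance $Ch^{s+1}$, and the values of $f/|\det DS|$ and $f/|\det DT|$ at paired points differ by $O(h^s)$. Hence $\|w\|_\infty\le Ch^s$. Put $R=\sum_{m<q}\cL_S^m$, which has norm at most $Cq$ on $L^\infty$. Since $Rw=f-\cL_S^qf$,
\begin{equation}\label{id}
\|f-g-Rw\|_\infty=\|\cL_S^q(f-1)\|_\infty\le C\theta^q,\qquad\text{and so}\quad\|f-g\|_\infty\le Cqh^s.
\end{equation}

\subsubsection{The corrected coefficients}
Fix $j\le J$, a grid point $s'\le s$ and $\Lambda=\Lambda_{j,s'}$. Let $F_k=U_{k,\Lambda}\circ T-U_{k,\Lambda}\circ S$. By duality we have the exact identity
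$$\mu(F_k)=\int U_{k,\Lambda}\,w=\beta_k(RV_\Lambda w).$$
By \eqref{V}, \eqref{id} and Bessel's inequality, the bias satisfies
$$\big|\big(\beta_k(g)+\mu(F_k)-\beta_k(f)\big)_k\big|_j\le\|R(w-V_\Lambda w)\|_2+C\theta^q\le Cq\Lambda^{-s}.$$

By \eqref{V} and \eqref{pilot}, $\|F_k\|_\infty\le Cq\Lambda h^{s+1}$ and $\|F_k\|_{C^1}\le Cq\Lambda$. For every $i\in I$ we have $i+q\le n/2$, so $S$ and $\Omega$ are $\sigma(X_{i+q})$-measurable. Therefore the variables $F_k(X_i)-P^qF_k(X_{i+q})$, taken in decreasing order of $i\in I$, are martingale differences on $\Omega$. Azuma's inequality and \eqref{mix} give, outside an event of probability $Ce^{-c\ell^2}$,
$$\Big|\frac1{\#I}\sum_{i\in I}F_k(X_i)-\mu(F_k)\Big|\le C\ell^4\Lambda h^{s+1}n^{-1/2}.$$
Since $\Lambda^{s'+1}=n^{(s'+1)/d}/\rho_j$, the norm $|\cdot|_j$ of these errors is at most
$$C\ell^{4+3(N+1)}\rho_j\Lambda n^{-(s'+1)/d}=C\ell^{3N+7}\Lambda^{-s'}.$$
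In the same way $|\bar\beta-\beta(f)|_j\le C\ell^2\rho_j$. There are polynomially many triples $(k,j,s')$. So, with probability at least $1-e^{-c\ell^2}$, the density $f$ belongs to $\mathcal C(s')$ for all $s'\le s$.

\subsubsection{Conclusion}
On this event, $f$ and $\widehat f_n$ both lie in $\mathcal C(s')$ for the largest grid point $s'\le s$, and $n^{s-s'}\le C$. Hence $u=\widehat f_n-f$ satisfies
$$\|u\|_\infty\le CA_nn^{-s/d},\qquad|\beta(u)|_j\le CA_n\min\{\rho_j,\ n^{-s/d}\rho_j^{2\kappa}\}.$$
If $\|\varphi\|_{C^t}\le1$, the part of the Fourier series of $\varphi$ with $|k|_\infty>2^j$ has $L^2$ norm at most $C2^{-jt}$. Thus
$$\|u\|_{-t}\le C\sum_{j\le J}2^{-jt}|\beta(u)|_j+C2^{-Jt}\|u\|_2.$$
The term with $2^{jd}=n^\xi$ is at most $CA_nn^{-\alpha(\xi)}$, and the last term is at most $CA_nn^{-\alpha(1)}$. The exceptional event is negligible because $\widehat f_n\le n$. This proves (i).\qed

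\subsection{A random change of coordinates}\label{gauss}
In this subsection $d\ge2$. Let $\e$ be the first basis vector of $\R^d$, and put
$$r=(n\ell^3)^{-1/d},\qquad\sigma=r^{s+1}/\ell,\qquad p=\lceil s\rceil+d+2.$$
Let $\eta$ be the centered stationary Gaussian field on $\T^d$ with Cameron--Martin norm
$$\|u\|_{\mathcal H}^2=\sigma^{-2}r^{-d}\sum_{|a|\le p}r^{2|a|}\|\partial^au\|_2^2,$$
and let $\Psi(x)=x+\eta(x)\e$. The Fourier coefficients of $\eta$ have variances at most $C\sigma^2r^d(1+r|k|)^{-2p}$. So $\Var\partial^a\eta(x)\le C\sigma^2r^{-2|a|}$ for $|a|\le\lceil s\rceil+2$. Dudley's entropy bound and interpolation between integer orders then give
\begin{equation}\label{eta}
\E\|\eta\|_{C^{s+1}}\le C\sigma r^{-s-1}\sqrt\ell\longrightarrow0.
\end{equation}

For distinct points $z_0,\dots,z_n$ of $\T^d$, with mutual distances $d_{ij}$, define the weights
$$W_i=\prod_{j\ne i,\ d_{ij}<r}(C_1r/d_{ij})^2,\qquad C_1=6\cdot2^{p+1}.$$
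The first lemma shows that $\Psi$ hides small displacements of the points, unless they form tight clusters. The second shows that clusters cost little along an orbit.

\begin{lem}\label{hide}
For all real $v_0,\dots,v_n$, the total variation distance between the laws of $(\Psi(z_i))_i$ and $(\Psi(z_i+v_i\e))_i$ is at most $C\sigma^{-1}(\sum_iW_iv_i^2)^{1/2}$.
\end{lem}

\begin{proof}
We may assume that $\sum W_iv_i^2\le\sigma^2$. Then $|v_i|\le(\sigma/r)d_{ij}$ for all $j\ne i$. Since $\sigma/r\to0$, the points $y_i=z_i+\tau v_i\e$, $0\le\tau\le1$, satisfy $d_{ij}/2\le|y_i-y_j|\le2d_{ij}$.

Let $\chi_0$ be smooth, supported in the open ball of radius $1/4$, with $\chi_0(0)=1$. In a chart around $y_i$, put
$$L_i(x)=\chi_0\Big(\frac{x-y_i}r\Big)\prod_{j\ne i,\ d_{ij}<r}\frac{\langle x-y_j,y_i-y_j\rangle}{|y_i-y_j|^2}.$$
Then $L_i(y_j)=\1_{i=j}$. Let $k_i$ be the number of affine factors. On the support of $L_i$, the factor of index $j$, and $r$ times its gradient, are bounded by $6r/d_{ij}$. By Leibniz's rule,
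$$\|L_i\|_{\mathcal H}^2\le C\sigma^{-2}(1+k_i)^{2p}\prod_{j\ne i,\ d_{ij}<r}(6r/d_{ij})^2.$$
The supports of $L_i$ and $L_j$ meet only if $d_{ij}<r$. Using $1+k\le2^k$, we get for all $u\in\R^{n+1}$
$$\Big\|\sum_iu_iL_i\Big\|_{\mathcal H}^2\le\sum_i(1+k_i)u_i^2\|L_i\|_{\mathcal H}^2\le C\sigma^{-2}\sum_iW_iu_i^2.$$
Let $\Sigma$ be the covariance matrix of $(\eta(y_i))_i$. The quantity $u^\top\Sigma^{-1}u$ is the least squared $\mathcal H$-norm of a function with values $u_i$ at the points $y_i$. Therefore $\Sigma^{-1}\le C\sigma^{-2}\operatorname{diag}(W_i)$.

The vector $(\Psi(y_i))_i$ is a fixed function of $(\tau v_i+\eta(y_i))_i$, which has law $\mathcal N(\tau v,\Sigma)$. Write $\Sigma=GG^*$, where $G:\mathcal H\to\R^{n+1}$ is evaluation at the $y_i$, and denote $d/d\tau$ by a dot. Then $\dot\Sigma=\dot GG^*+G\dot G^*$, and $G^*\Sigma^{-1/2}$ is an isometry. The Fisher information in $\tau$ is thus
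\begin{align*}
v^\top\Sigma^{-1}v+\tfrac12\|\Sigma^{-1/2}\dot\Sigma\Sigma^{-1/2}\|_{HS}^2&\le v^\top\Sigma^{-1}v+2\operatorname{tr}(\Sigma^{-1}\dot G\dot G^*)\\
&\le C\sigma^{-2}\sum_iW_iv_i^2\,\big(1+2\Var\partial_1\eta(0)\big).
\end{align*}
The last variance is bounded. The total variation distance is at most the integral over $\tau$ of the square root of the Fisher information.
\end{proof}

\begin{lem}\label{cluster}
Let $(z_0,\dots,z_n)$ be a stationary orbit of $T\in\cE$, with $d\ge2$. With probability tending to $1$ uniformly in $T$, the points are distinct and $\sum_iW_i\le n\ell$.
\end{lem}

\begin{proof}
We first check that $\P(d_{0k}\le u)\le Cu^d$ for all $k\ge1$ and $u\le1$. Each inverse branch $\tau$ of $T^k$ on $Q=[0,1]^d$ is $\lambda^{-1}$-Lipschitz, so $y\mapsto y-\tau(y)$ is uniformly bi-Lipschitz. The set of $y\in Q$ that it sends within $u$ of $\Z^d$ has measure at most $Cu^d$. By Lemma \ref{std}(c), the image of this set under $\tau$ has measure at most $Cu^d|\tau(Q)|$. The claim follows by summing over the branches.

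Let $\Omega'$ be the event that $d_{ij}>2r$ whenever $0<|i-j|<q$, and that $d_{ij}\ge n^{-2}$ for all $i\ne j$. Its complement has probability at most $Cnqr^d+Cn^{2-2d}\to0$. Put $\Gamma(y)=(C_1r/|y|)^2\1_{\{n^{-2}\le|y|<r\}}$. On $\Omega'$,
$$W_i\le\sum_E\prod_{j\in E}\Gamma(z_j-z_i),$$
where $E$ ranges over the sets of times other than $i$ such that the elements of $E\cup\{i\}$ are at least $q$ apart.

Partition $\T^d$ into cubes $Q$ of side $n^{-3}$. By \eqref{mix}, $P^k\1_Q\le C|Q|$ for $k\ge q$. By successive conditioning, the probability that $m+1$ points at such times fall in prescribed cubes is at most $(C|Q|)^{m+1}$. Moving the points within their cubes, we can bound $\Gamma$ by $\bar\Gamma(y)=(2C_1r/|y|)^2\1_{\{n^{-2}/2\le|y|\le2r\}}$. Because $d\ge2$, we have $\int\bar\Gamma\le Cr^d\ell$. Hence
$$\E[W_i\1_{\Omega'}]\le C\sum_{m\ge0}(Cnr^d\ell)^m\le C.$$
Markov's inequality concludes the proof.
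\end{proof}

\subsection{Proof of Theorem \ref{th}, lower bounds}\label{low}
We prove the lower bound $\ell^{-C}n^{-\alpha(\xi)}$ in two cases, which together give (ii). The construction uses integers $j,K\ge0$, the frequency $\Lambda=2^{j+K}$ and an amplitude $\eps$.
\begin{description}
\item[Case 1] $\xi=1$ and $d\ge1$. Take $2^{jd}\asymp n\ell$, $K=0$ and $\eps=\ell^{-2}2^{-js}$. Put $\eta=0$ and $\Psi=\mathrm{id}$.
\item[Case 2] $0\le\xi<1$ and $d\ge2$. Take $2^{jd}\asymp n^\xi$, with $j=0$ if $\xi=0$. With $\rho=n^{-(1-\xi)/2}$, take
$$\Lambda\asymp n^{1/d}\rho^{-1/(s+1)},\qquad\eps=\ell^{-3s-6}\min\{\rho,\Lambda^{-s}\}.$$
Let $\eta$ and $\Psi$ be as in Section \ref{gauss}.
\end{description}
In both cases $K\le C\ell$, $\eps\ell\to0$, $\eps\Lambda^s\to0$ and $\eps2^{-jt}\ge\ell^{-C}n^{-\alpha(\xi)}$.

\subsubsection{Maps with prescribed densities}
Choose $D\asymp2^{jd}$ smooth functions $B_1,\dots,B_D$ on $\T^d$, with disjoint supports of measure at most $1/D$, such that, writing $b_k=\partial_1B_k$,
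$$B_k(x+\e/2)=-B_k(x),\qquad\|\partial^aB_k\|_\infty\le C_a2^{j(|a|-1)},\qquad\|b_k\|_2^2\asymp1/D.$$
For $j\ge1$, put a rescaled bump in each dyadic cube of side $2^{-j}$ in $\{x_1<1/2\}$, and subtract its translate by $\e/2$. For $j=0$, take $D=1$ and $B_1=(2\pi)^{-1}\sin2\pi x_1$.

For $\omega\in\{-1,1\}^D$, let $B_\omega=\sum_k\omega_kB_k$ and $b_\omega=\partial_1B_\omega$. Define
$$\Phi_\omega(x)=x+\eps\sum_{m=0}^K2^{-m}B_\omega(2^mx)\,\e,\qquad f_\omega(x)=\det D\Phi_\omega(x)=1+\eps\sum_{m=0}^Kb_\omega(2^mx).$$
Let $\Phi_\omega^-$ and $f_\omega^-$ be given by the same sums stopped at $K-1$. We have $f_\omega(x)=f_\omega^-(2x)+\eps b_\omega(x)$. By the antisymmetry of $b_\omega$, the doubling map sends the density $f_\omega$ to $f_\omega^-$. The diffeomorphisms $\Phi_\omega$ and $\Phi_\omega^-$ send $f_\omega$ and $f_\omega^-$ to $1$. Hence
$$T_\omega(x)=\Theta_\omega^{-1}(2x),\qquad\text{where }\Theta_\omega=(\Phi_\omega^-)^{-1}\circ\Phi_\omega,$$
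preserves $f_\omega$. The derivatives of $\Phi_\omega$ and $\Phi_\omega^-$ are within $C\eps\Lambda^s$ of the identity in $C^s$. So $\|DT_\omega-2\,\mathrm{Id}\|_{C^s}\to0$ and $T_\omega\in\cE$.

Our prior draws $\omega$ uniformly, draws $\eta$ independently, and sets $T=\Psi\circ T_\omega\circ\Psi^{-1}$. By \eqref{eta}, $T$ is well defined and lies in $\cE$ with probability tending to $1$. Its stationary orbit is $X_i=\Psi(z_i)$, where $(z_i)$ is a stationary orbit of $T_\omega$, independent of $\eta$. We use this formula to define $(X_i)$ for every value of $\eta$. Let $P_\omega$ be the law of $(X_0,\dots,X_n)$ given $\omega$, and let $\omega^k$ be $\omega$ with its $k$th sign changed. We claim that, uniformly in $\omega$,
\begin{equation}\label{tv}
\frac1D\sum_k\TV(P_\omega,P_{\omega^k})\longrightarrow0.
\end{equation}

\subsubsection{Proof of \eqref{tv}}
We have $\Theta_\omega(y)=y+u_\omega\e$, where $u_\omega$ solves
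$$\int_0^{u_\omega}f_\omega^-(y+v\e)\,dv=\eps2^{-K}B_\omega(2^Ky).$$
Since $f_\omega^-\ge1/2$, we get $|u_\omega|\le C\eps/\Lambda$. Subtracting the equations for $\omega$ and $\omega^k$ gives
$$|u_\omega-u_{\omega^k}|\le4\eps2^{-K}|B_k(2^Ky)|+2\Big|\int_0^{u_\omega}(f_\omega^--f_{\omega^k}^-)(y+v\e)\,dv\Big|.$$
The supports are disjoint, so $\sum_k|f_\omega^--f_{\omega^k}^-|\le C\eps\ell$, and likewise for $f_\omega$. Thus
\begin{equation}\label{theta}
\sum_k|\Theta_\omega(y)-\Theta_{\omega^k}(y)|\le C\eps/\Lambda\qquad\text{for all }y.
\end{equation}

We generate the orbit of $T_\omega$ backwards, in $\R^d$. Draw $z_n\in[0,1)^d$ with density $f_\omega$. Given $z_{i+1}$, its preimages are $x_a=(\Theta_\omega(z_{i+1})+a)/2$, $a\in\{0,1\}^d$, and $T_\omega$ has the same Jacobian at all of them. So we draw $a_i=a$ with probability $f_\omega(x_a)/\sum_{a'}f_\omega(x_{a'})$ and put $z_i=x_{a_i}$. Let $Q_\omega$ be the law of the code $\zeta=(z_n,a_{n-1},\dots,a_0)$.

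If the same code is read with $\omega^k$ in place of $\omega$, it produces points $z_i+v_{ik}\e$, where $v_{nk}=0$ and
$$|v_{ik}|\le\tfrac34|v_{i+1,k}|+\tfrac12|\Theta_\omega(z_{i+1})-\Theta_{\omega^k}(z_{i+1})|.$$
By \eqref{theta},
\begin{equation}\label{v}
\sum_k|v_{ik}|\le C\eps/\Lambda\qquad\text{for all }i.
\end{equation}
Let $\delta_k(\zeta)$ be the total variation distance between the laws of $(\Psi(z_i))_i$ and $(\Psi(z_i+v_{ik}\e))_i$ for a fixed code. Then
$$\TV(P_\omega,P_{\omega^k})\le\TV(Q_\omega,Q_{\omega^k})+\E_{Q_\omega}\delta_k(\zeta).$$

Consider the first term. The shift $v_{ik}$ does not depend on $a_i$, and each $f_{\omega^k}$ is $C\eps\Lambda$-Lipschitz. So \eqref{v} gives $\sum_k|f_\omega(x_a)-f_{\omega^k}(x_a+v_{ik}\e)|\le C\eps\ell$. The density of $z_n$ and all conditional probabilities are bounded below. Bounding each conditional Kullback divergence by the $\chi^2$ divergence, we get $\sum_k\mathrm{KL}(Q_\omega,Q_{\omega^k})\le Cn\eps^2\ell^2$. By Pinsker's inequality, in both cases,
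$$\frac1D\sum_k\TV(Q_\omega,Q_{\omega^k})\le C\eps\ell\sqrt{n/D}\longrightarrow0.$$

Consider the second term. In Case 1, $\Theta_\omega=\Theta_{\omega^k}$ outside the support of $B_k$. So $\delta_k=0$ unless one of $z_1,\dots,z_n$ lies in this support, and $D^{-1}\sum_k\delta_k\le n/D\to0$. In Case 2, Lemmas \ref{hide} and \ref{cluster} and \eqref{v} give, with $Q_\omega$-probability tending to $1$,
$$\frac1D\sum_k\delta_k\le\frac C\sigma\Big(\frac1D\sum_iW_i\sum_kv_{ik}^2\Big)^{1/2}\le\frac{C\eps\sqrt\ell}{\sigma\Lambda\rho}.$$
Now $\eps/\Lambda\le\ell^{-3s-6}\Lambda^{-s-1}\le C\ell^{-3s-6}n^{-(s+1)/d}\rho$, while $\sigma\ge\ell^{-3s-4}n^{-(s+1)/d}$. The bound is therefore $O(\ell^{-3/2})$. As $\delta_k\le1$, this proves \eqref{tv}.

\subsubsection{The signs survive the change of coordinates}
Let $Y_k=\int(b_k\circ\Psi)f_\omega$, which equals $\int b_kf_T$ when $T\in\cE$. We show that, uniformly in $k$ and $\omega$,
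\begin{equation}\label{sep}
\E_\eta\big|Y_k-\eps\omega_k\|b_k\|_2^2\big|=o(\eps/D).
\end{equation}
The function $\bar b_k=\E_\eta[b_k\circ\Psi]$ is an average of translates of $b_k$, so it changes sign under translation by $\e/2$. It is thus orthogonal to $1$ and to $b_\omega(2^m\cdot)$ for $m\ge1$, and $\E_\eta Y_k=\eps\int\bar b_kb_\omega$. This proves \eqref{sep} in Case 1.

In Case 2, $\|\bar b_k-b_k\|_1\le C\sigma2^j/D=o(1/D)$, which settles the mean. For the variance we use the Gaussian Poincar\'e inequality, the bound $\|u\|_2^2\le\sigma^2r^d\|u\|_{\mathcal H}^2$ and the stationarity of $\eta$:
$$\Var_\eta Y_k\le C\sigma^2r^d\,\E_\eta\|(\partial_1b_k)\circ\Psi\|_2^2\le C\sigma^2r^d4^j/D\le C(\sigma2^j\rho/D)^2.$$
Since $\Lambda^{-s}\ge c\Lambda\sigma\rho$, we have $\sigma2^j\rho/\eps\le C\ell^{3s+6}\max\{\sigma2^j,2^j/\Lambda\}$. Both terms in the maximum decay like a power of $n$, the second one because $\xi<1$. This proves \eqref{sep}.

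\subsubsection{Conclusion}
We finish as in Assouad's lemma \cite[Chapter 2]{Ts}. Let $\widetilde m_k$ be any estimators of the numbers $\int b_kf_T$. By \eqref{tv}, the probability that $\omega_k\widetilde m_k\le0$, averaged over $k$, is at least $1/2-o(1)$. By \eqref{eta} and \eqref{sep}, for each $k$ we have $T\in\cE$ and $\omega_kY_k\ge c\eps/D$ with probability $1-o(1)$. Therefore
$$\sup_{T\in\cE}\E\sum_k\Big|\widetilde m_k-\int b_kf_T\Big|\ge c\eps.$$
For $\xi=0$ this is (iii). For (ii), take $\widetilde m_k=\int b_k\widetilde f_n$. Since $\|\sum_k\pm b_k\|_{C^t}\le C2^{jt}$ for all choices of signs, the sum above is at most $C2^{jt}\|\widetilde f_n-f_T\|_{-t}$.\qed

\subsection{Proofs of the results of Section \ref{ex}}
Both lower bounds use a two-point argument. Suppose that $T_0=T_1$ outside a set $A$, and let $f_0,f_1$ be the invariant densities. An initial point whose $T_0$-orbit avoids $A$ before time $n$ produces the same data under both maps. Integrating the triangle inequality over such points against $f_0\wedge f_1$ gives, for every estimator,
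\begin{equation}\label{two}
\sum_{i=0,1}\E_{T_i}\|\widetilde f_n-f_i\|_1\ge\|f_0-f_1\|_1\Big(\int f_0\wedge f_1-\P_{T_0}(X_k\in A\text{ for some }k<n)\Big).
\end{equation}
We write $G(x)$ for the length of the gap containing $x$.

\subsubsection{Theorem \ref{thP}, upper bound}
For an interval $I$ we have $P^k\1_I=\mu(I)+O(\theta^k)$. By Lemma \ref{hit}, $\P(G(x)>v)\le Ce^{-cnv}$, so $\E G(x)^2\le Cn^{-2}$ for each $x$. Call a gap bad if it is an end gap or contains a break point, and put
$$\Xi=\sum_{J\text{ gap}}|J|^2+\sum_{J\text{ bad}}|J|.$$
The first sum equals $\int G$, and there are at most $M+2$ bad gaps, each containing a given point. Hence $\E\,\Xi^2\le Cn^{-2}$.

On a good gap $J$, the map $\Theta=S^{-1}\circ T$ is a diffeomorphism of $J$ that fixes its endpoints. It satisfies $|\Theta'-1|\le M|J|$ and $|\Theta(x)-x|\le M|J|^2$. So
$$\|(\cL_T-\cL_S)(u\1_J)\|_1\le\int_J|u-(u\circ\Theta)\Theta'|\le C|J|^2\|u\|_{BV}.$$
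On a bad gap we use the bound $2|J|\,\|u\|_\infty$. Thus $\|(\cL_T-\cL_S)u\|_1\le C\Xi\|u\|_{BV}$.

Write $\widehat f=\widehat f_n^{\,\mathcal P}$ and $Z=1+n\Xi$. The criterion at $f$ is at most $CZ/n$. Therefore $\|\widehat f\|_{BV}\le CZ$ and $\|\cL_T\widehat f-\widehat f\|_1\le CZ^2/n$. Since $\cL_T$ contracts $L^1$,
$$\|\widehat f-f\|_1\le k\|\cL_T\widehat f-\widehat f\|_1+\|\cL_T^k\widehat f-f\|_1\le CkZ^2/n+C\theta^kZ.$$
Take $k=\lceil C\log n\rceil$ and use $\E Z^2\le C$.

\subsubsection{Theorem \ref{thP}, lower bound}
Let $\delta=1/(4n)$. For $i=0,1$, define modulo $1$
$$T_i(x)=16x\ \text{ if }x<\tfrac12+i\delta,\qquad T_i(x)=16x+\tfrac12\ \text{ otherwise.}$$
Let $V$ denote total variation on the circle. Cutting $u$ at $0$ and at $1/2+i\delta$ gives $V(\cL_{T_i}u)\le(V(u)+4\|u\|_\infty)/16$. If $\int u=0$, then $\|u\|_\infty\le V(u)/2$, and so $V(\cL_{T_i}u)\le\frac3{16}V(u)$. Also $V(\cL_{T_i}1)\le1/4$. It follows that $f_i=\lim_k\cL_{T_i}^k1$ exists, that $\|f_i-1\|_\infty\le2/13$, and that $T_i\in\mathcal P(M,\theta)$ for an absolute constant $M$. Moreover $f_0=1$.

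Let $w=f_1-\cL_{T_0}f_1$, so that $f_1-1=\sum_{k\ge0}\cL_{T_0}^kw$. The two maps differ only on $A=[1/2,1/2+\delta)$. Hence $w=w_0-w_0(\cdot-1/2)$, where
$$w_0(y)=\tfrac1{16}f_1(\tfrac12+\tfrac y{16})\1_{[0,16\delta)}(y),\qquad\int w_0\ge\delta/2,\qquad V(w_0)\le C.$$
The map $T_0$ dilates by $16$ to the right of its fixed points $0$ and $1/2$. Let $k_0$ be the largest integer with $16^{k_0+1}\delta\le1/2$. For $k\le k_0$, the function $\cL_{T_0}^kw$ is $16^{-k}w_0(16^{-k}\cdot)$ minus its translate by $1/2$. Its integral over $[0,1/2)$ is thus at least $\delta/2$. Also $V(\cL_{T_0}^{k_0}w)\le C\delta$, so the later terms contribute $O(\delta)$ in total. Therefore
$$\|f_1-f_0\|_1\ge k_0\delta/2-C\delta\ge c(\log n)/n.$$
The last factor in \eqref{two} is at least $11/13-1/4$.\qed

\subsubsection{Theorem \ref{thI}, inducing}
Let $a,b$ be the inverses of the two branches of $T$, let $\tau_k=b\circ a^k$, and let $\cJ u=\sum_k\tau_k'\cdot(u\circ\tau_k)$. Write $x_k=a^k(x)$ and $\widehat x_k=\widehat a^k(x)$. The assumptions give $a(x)\asymp x$ and $x-a(x)\asymp x^{1+\gamma}$, hence $a^k(1)\le Ck^{-1/\gamma}$. The maps $a$ and $\widehat a$ are concave and increasing, they fix $0$, and $cx\le\widehat a(x)\le a(x)$. By concavity of $a^k$,
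\begin{equation}\label{conc}
(a^k)'(x)\le\frac{x_k-x_{k+1}}{x-x_1}\le C\,\frac{x_k-x_{k+1}}{x^{1+\gamma}},
\end{equation}
and the same holds for $\widehat a$ and $\widehat x_k$. In particular $\cJ1+\widehat\cJ1\le Cx^{-\gamma}$.

On $Y$, the $\tau_k$ are the inverse branches of the first return map $F$, and $\cJ$ is its transfer operator. We have $\tau_k'\le1/\lambda$. By \eqref{conc}, $|(\log\tau_k')'|\le C+C\sum_ix_i^{\gamma-1}(x_i-x_{i+1})\le C$ on $Y$. For full-branch maps with such expansion and distortion bounds, \cite[Section 2.1]{KKM} provides an invariant density $f_Y$ and uniform constants $C$ and $\theta<1$ with
\begin{equation}\label{ind}
f_Y\asymp1,\qquad\|f_Y\|_{C^1}\le C,\qquad\Big\|\cJ^ku-f_Y\int_Yu\Big\|_{L^\infty(Y)}\le C\theta^k\|u\|_{C^1}.
\end{equation}
The invariant density of $T$ is $f=\cJ f_Y/\int_0^1\cJ f_Y$, and the denominator lies in $[1,C]$.

\subsubsection{Theorem \ref{thI}, a deterministic bound}
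Let $\beta=\gamma(1-\gamma)/3$. Let $H$ be the least $h>0$ such that $G(x)\le\max\{h,h^{1-\beta}x^\beta\}$ for all $x$. Then $H\le\Delta\le H^{1-\beta}$. We show that
\begin{equation}\label{det}
\|\widehat f_n^{\,\mathcal I}-f\|_1\le CH^{1-\gamma}.
\end{equation}

Put $\varrho(x)=(H/x)^{1-\beta}$. The points $a(x)$ and $\widehat a(x)$ lie in the same gap $J$, and $\widehat a'(x)=1/T'(y)$ for some $y\in J$. Hence
$$|\log(\widehat a'(x)/a'(x))|\le C|y^\gamma-a(x)^\gamma|\le C\min\{x^{\gamma-1}|J|,|J|^\gamma\}\le Cx^\gamma\varrho(x).$$
Here the first term of the minimum is used for $x\ge H$, and the second for $x<H$, together with $\gamma\le1-\beta$. Integrating from $0$ gives $|\log(\widehat a(x)/a(x))|\le Cx^\gamma\varrho(x)$. Similarly $|\log(\widehat b'/b')|+|\widehat b-b|\le CH^{1-\beta}$.

By concavity, $\widehat a$ is $1$-Lipschitz in the coordinate $\log x$. Therefore
$$\Big|\log\frac{\widehat x_k}{x_k}\Big|\le C\sum_{i<k}x_i^\gamma\varrho(x_i)\le C\sum_{i<k}(x_i-x_{i+1})\frac{\varrho(x_i)}{x_i}\le C\int_{x_k}^\infty\varrho(y)\frac{dy}y\le C\varrho(x_k).$$
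Let $x\ge H$, and let $k_0$ be the first index with $x_{k_0}<H$. For $i\le k_0$ we have $\varrho(x_i)\le C$, so $\widehat x_i\asymp x_i$ and
$$|\log(\widehat a'(\widehat x_i)/a'(x_i))|\le C\widehat x_i^\gamma\varrho(\widehat x_i)+Cx_i^\gamma|\log(\widehat x_i/x_i)|\le Cx_i^\gamma\varrho(x_i).$$
Summing as above, $|\log(\widehat\tau_k'(x)/\tau_k'(x))|+|\widehat\tau_k(x)-\tau_k(x)|\le C\varrho(x_k)$ for $k<k_0$. By \eqref{conc}, the terms $k\ge k_0$ contribute at most $CHx^{-1-\gamma}$ to $\cJ1$ and to $\widehat\cJ1$. Since $\sum_k(x_k-x_{k+1})\varrho(x_k)\le\int_0^x\varrho\le Cx\varrho(x)$ and $H\le x\varrho(x)$, we obtain
\begin{equation}\label{JJ}
|\widehat\cJ u(x)-\cJ u(x)|\le C\|u\|_{C^1}\,x^{-\gamma}\min\{1,\varrho(x)\}.
\end{equation}
This also holds for $x<H$, because $\cJ1+\widehat\cJ1\le Cx^{-\gamma}$.

By \eqref{JJ}, the criterion defining $\widehat u$ is at most $CH^{1-\beta}$ at $f_Y$. So $\|\widehat u\|_{C^1}\le CH^{1-\beta}/\Delta\le CH^{-\beta}$, and then $\|\cJ\widehat u-\widehat u\|_{L^\infty(Y)}\le CH^{1-2\beta}$. The powers of $\cJ$ are uniformly bounded on $L^\infty(Y)$. Using \eqref{ind} with $k=\lceil C\log(2/H)\rceil$, and $2\beta<\gamma$, we get
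$$\|\widehat u-f_Y\|_\infty\le CkH^{1-2\beta}+C\theta^kH^{-\beta}\le CH^{1-\gamma}.$$
Finally $\int_0^1x^{-\gamma}\min\{1,\varrho(x)\}\,dx\le CH^{1-\gamma}$, since $\beta<\gamma$. Hence
$$\|\widehat\cJ\widehat u-\cJ f_Y\|_1\le\|\widehat\cJ(\widehat u-f_Y)\|_1+\|(\widehat\cJ-\cJ)f_Y\|_1\le CH^{1-\gamma},$$
and normalizing gives \eqref{det}.

\subsubsection{Theorem \ref{thI}, the size of $H$}
The time of the first visit to $Y$ exceeds $n/4$ with probability at most $\mu([0,Cn^{-1/\gamma}])\le Cn^{\gamma-1}$. The position of this visit has density $\sum_k(a^k)'\cdot(f\circ a^k)$ on $Y$, which is bounded by \eqref{conc}. So, up to a constant factor in probabilities, the successive visits form a stationary orbit of $F$.

The return time $R$ equals $k+1$ on $\tau_k(Y)$, so $\P(R>k)\le Ck^{-1/\gamma}$. Let $\bar R=R\wedge n$. Since $1-1/\gamma\le\gamma-1$, we have $\E\bar R^2\le Cn^\gamma$. Moreover $\|\cJ(f_Y\bar R)\|_{C^1(Y)}\le C\sum_k(k+1)|\tau_k(Y)|\le C$. By \eqref{ind}, the covariance of $\bar R$ and $\bar R\circ F^i$ is $O(\theta^i)$ for $i\ge1$. Take $m=\lfloor cn\rfloor$ with $m\,\E R\le n/4$. Chebyshev's inequality gives
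$$\P\Big(\sum_{i<m}R\circ F^i>n/2\Big)=\P\Big(\sum_{i<m}\bar R\circ F^i>n/2\Big)\le Cn^{\gamma-1}.$$
Thus the event $\Omega''$ that the first $m$ visits occur by time $3n/4$ has probability at least $1-Cn^{\gamma-1}$.

The cylinders of $F^k$ have length at most $\lambda^{-k}$. By bounded distortion, $c(|I|-2\lambda^{-k})\le\cJ^k\1_I\le C(|I|+2\lambda^{-k})$ on $Y$ for every interval $I\subset Y$. So Lemma \ref{hit} applies to $F$. On $\Omega''$, if an interval $I\subset[0,1]$ lies in a gap, then the first $m$ visits avoid $b(I)$, and $|b(I)|\ge c|I|$. This has probability at most $Ce^{-cn|I|}$.

If $H>h$, there is an $x$ with $G(x)>\max\{h,h^{1-\beta}x^\beta\}$. Let $j\ge0$ be the least integer with $x\le2^jh$. Then $G(x)>h2^{j\beta}/2$. So a gap contains one of the first $2^{j+3}$ intervals of the grid of step $h2^{j\beta}/4$. For $h\ge1/n$ we obtain
$$\P(H>h,\ \Omega'')\le C\sum_{j\ge0}2^j\exp(-cnh2^{j\beta})\le Ce^{-cnh}.$$
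As $H\le1$, it follows that $\E H^{1-\gamma}\le Cn^{\gamma-1}$. With \eqref{det}, this proves the upper bound.

\subsubsection{Theorem \ref{thI}, lower bound}
Let $T_0$ be the Liverani--Saussol--Vaienti map, whose density satisfies $f_0(x)\asymp x^{-\gamma}$ by \cite{Th}. Fix a smooth nonzero $\psi\ge0$, supported in $(1,2)$, with $\|\psi''\|_\infty$ small. For small $\delta$, the map $T_1(x)=T_0(x)+\delta^{1+\gamma}\psi(x/\delta)$ lies in $\mathcal I$. We claim that $\|f_0-f_1\|_1\ge c\delta^{1-\gamma}$.

We may assume that $\|f_0-f_1\|_1\le\delta^{1-\gamma}$. Both densities are uniformly Lipschitz on $Y$, so $\sup_Y|f_0-f_1|\to0$ as $\delta\to0$. Apply the invariance of $\mu_i$ to the interval $[0,T_ix]$. Uniformly in $x\in[\delta,2\delta]$, this gives
$$\mu_i([x,T_ix])=\mu_i\big([\tfrac12,\tfrac12(1+T_ix)]\big)=\tfrac x2f_0(\tfrac12)+o(\delta),\qquad i=0,1.$$
Therefore
$$(\mu_0-\mu_1)([x,T_1x])=\mu_0([T_0x,T_1x])+o(\delta)\ge c\delta\psi(x/\delta)-o(\delta).$$
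Integrate over $x\in[\delta,2\delta]$. The right side gives at least $c\delta^2$. By Fubini's theorem, the left side gives at most $C\delta^{1+\gamma}\|f_0-f_1\|_1$. The claim follows.

A $T_0$-orbit enters $A=[0,2\delta]$ only from $[1/2,1/2+\delta]$. It thus visits $A$ before time $n$ with probability at most $C\delta^{1-\gamma}+Cn\delta$. Both densities are bounded below on $Y$, so $\int f_0\wedge f_1\ge c$. We conclude by taking $\delta=c'/n$ in \eqref{two}, with $c'$ small.\qed

\end{document}
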